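\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Bas}{\mathrm{Bas}}
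\newcommand{\IndCoh}{\mathrm{IndCoh}}
\newcommand{\Irr}{\mathrm{Irr}^{\mathrm{spec}}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\frob}{\mathrm{frob}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\wh}{\widehat}
\newcommand{\mc}{\mathcal}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathfrak h}
\newcommand{\pp}{\mathsf p}
\newcommand{\qq}{\mathsf q}
\newcommand{\ext}{{\textstyle\bigwedge}}

\title{Simple sheaves on the stack of $L$-parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the coherent complexes on the stack of $L$-parameters that play the role of irreducible representations in the categorical local Langlands conjecture, for every quasi-split group and on every Newton stratum. They give the simple objects of a $t$-structure for which all Eisenstein series are exact and Hecke operators are exact up to a shift by Frobenius weights. The simple objects are explicit. They are indexed by enhanced parameters with no monodromy and with possibly non-semisimple Frobenius. We prove a character formula of Kazhdan--Lusztig type for them, and a decomposition theorem for their Hecke translates.
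\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $G$ be a quasi-split reductive group over a $p$-adic field $F$ with residue field $\mathbb F_q$. The categorical local Langlands conjecture of Fargues and Scholze \cite{FS} (see also \cite{Zhu,Hel,BCHN}) asks for an equivalence
\begin{equation}\label{eq:CLLC}
D(\Bun_G,\overline{\Q}_\ell)\simeq\IndCoh(\Par_G).
\end{equation}
On the left, every irreducible smooth representation $\pi$ of a group $G_b(F)$, $b\in B(G)$, has two extensions $i_{b\sharp}\pi$ and $i_{b!}\pi$, which agree if $b$ is basic. This raises two questions.
\begin{itemize}
\item Which coherent complexes belong to $\pi$?
\item What do Hecke operators do to them?
\end{itemize}
The second is the spectral form of the problem of describing the cohomology of local Shimura varieties.

The work of Bertoloni Meli and Koshikawa \cite{BMK} allows one to pose these questions without assuming \eqref{eq:CLLC}. For basic $b$ they construct a subcategory $\Bas(\Par_G)^{\kappa(b)}$ that stands for the representations of $G_b(F)$. It has mutually orthogonal compact generators $\mc S$, the generalized coherent Springer sheaves, which stand for Bernstein's projective generators. Each $\End(\mc S)$ is an ordinary algebra. A general $b$ comes from a basic element $b_M$ of a standard Levi subgroup $M_b$, strictly dominant for the standard parabolic subgroup $P_b$. The spectral Eisenstein series $\Eis_{P_b}$ and $\Eis_{P_b^\op}$ then stand for $i_{b\sharp}$ and $i_{b!}$.

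\begin{definition}
Let $\Irr(b)$ be the set of simple right modules $\pi$ over the algebras $\End(\mc S)$, where $\mc S$ runs over the generators of $\Bas(\Par_{M_b})^{\kappa(b_M)}$. The \emph{sheaf of $\pi$} is
\[
\mc F_\pi=\pi\otimes^{L}_{\End(\mc S)}\mc S\in\IndCoh(\Par_{M_b}).
\]
\end{definition}

In \cite{BMK} the sheaf $\mc F_\pi$ is determined for cuspidal $\pi$, and the general case is left open (see \S1.2.1 there). We answer both questions for all $\pi$. The answer uses a variant of enhanced $L$-parameters, in which the unipotent part of Frobenius takes the place of the monodromy operator.

\begin{definition}
An \emph{enhanced Weil parameter} is a pair $(\varphi,\tau)$, up to $\wh G$-conjugacy. Here $\varphi\colon W_F\to{}^LG$ is a Weil parameter, not necessarily semisimple, and $\tau$ is an irreducible algebraic representation of its centralizer $S_\varphi\subset\wh G$.
\end{definition}

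Fix a semisimple parameter $\lambda$. Let $H$ be its centralizer, $\mc N\subset\h$ the nilpotent cone in the Lie algebra of $H$, and $V$ the space of $N$ such that $(\lambda,N)$ is a Weil--Deligne parameter. Let $\mc C_\lambda$ be the category of coherent complexes on $\Par_G$ set-theoretically supported over $\lambda$. Near this fiber, $\Par_G$ is the derived stack
\[
Y=\{(x,N)\in\h\times V\mid xN=0\}/H,
\]
on which Frobenius is $\lambda(\frob)\exp(x)$. It has a projection $\varpi\colon Y\to\h/H$ with zero section $z$.

The Weil parameters over $\lambda$ are the points $x\in\mc N$, and $S_\varphi=Z_H(x)$. So the enhanced Weil parameters over $\lambda$ index the simple objects $\IC(\varphi,\tau)$ of the category $\mc P$ of perverse coherent sheaves on $\h/H$ supported on $\mc N$. Finally, the eigenvalues of Frobenius grade every representation of $H$ by a rational number, which we call the \emph{height}. It is normalized so that $V$ has height $1$ (\S\ref{ss:model}).

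\begin{theorem}\label{thm:I}
There are abelian subcategories $\mc A_\lambda(a)\subset\mc C_\lambda$ of finite length, indexed by $a\in\Q$, such that $\mc A_\lambda(a)[1]=\mc A_\lambda(a-1)$ and $\bigoplus_{0\le a<1}\mc A_\lambda(a)$ is the heart of a bounded $t$-structure. They have the following properties.
\begin{itemize}
\item For every parabolic subgroup $P$ and every lift $\lambda_M$ of $\lambda$ to its Levi subgroup, $\Eis_P$ maps $\mc A_{\lambda_M}(a)$ to $\mc A_\lambda(a)$ (Corollary \ref{cor:eis}).
\item Tensoring with a representation of height $s$ maps $\mc A_\lambda(a)$ to $\mc A_\lambda(a-s)$. Grothendieck--Serre duality maps it to $\mc A_\lambda(\rk H-a)$ (Proposition \ref{prop:t}).
\item Up to shift, the simple objects are exactly the images
\[
\mc L(\varphi,\tau)=\im\bigl(\varpi^*\IC(\varphi,\tau)\to z_*\IC(\varphi,\tau)\bigr),
\]
and these are pairwise distinct (Proposition \ref{prop:simple}).
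\end{itemize}
\end{theorem}

Concretely, $\mc L(\varphi,\tau)$ is the totalization of a complex
\[
\cdots\to\mc O_V\otimes L_2\to\mc O_V\otimes L_1\to\mc O_V\otimes L_0,
\qquad
L_k=\im\bigl(\ext^kx\text{ on }\ext^kV^*\otimes\IC(\varphi,\tau)\bigr).
\]
The differential is contraction with $N$, and the image is taken in $\mc P$.

Let $T$ be a maximal torus of $H\cap\wh G_\der$. Put $Z=\sum_\alpha[-\alpha,0]\subset X^*(T)_\Q$, where $\alpha$ runs over the weights of $V$ with multiplicity. The second theorem identifies the simple objects with irreducible representations.

\begin{theorem}\label{thm:II}
Let $b\in B(G)$ and $\pi\in\Irr(b)$.
\begin{itemize}
\item If $b$ is basic, then $\mc F_\pi$ is a shift of some $\mc L(\varphi,\tau)$. A pair $(\varphi,\tau)$ occurs in this way if and only if all weights of the derived fibers of the $L_k$ at $0\in\h$ lie in $Z$ (\S\ref{ss:basic}).
\item In general, $\Eis_{P_b}\mc F_\pi$ has a unique simple quotient, and this is the unique simple subobject of $\Eis_{P_b^\op}\mc F_\pi$ (Theorem \ref{thm:nonbasic}).
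\item Sending $\pi$ to the label of this simple object is a bijection
\[
\coprod_{b\in B(G)}\Irr(b)\xrightarrow{\ \sim\ }\{\text{enhanced Weil parameters}\},
\]
and $Z(\wh G)^\Gamma$ acts on $\tau$ by $\kappa(b)$ (\S\ref{ss:nonbasic}).
\end{itemize}
\end{theorem}

The third theorem makes the simple objects computable. Put $K=K_0(\mc P)$, and give $K[v^{\pm1}]$ the involution $v\mapsto v^{-1}$. For a representation $U$ of $H$, the action of $x$ on $U$ is a nilpotent endomorphism $x_U$ of $U\otimes E$ for every $E\in\mc P$. Write $\gr^{\mathrm m}_i$ for the graded pieces of its monodromy filtration. Define a $\Z[v^{\pm1}]$-linear operator on $K[v^{\pm1}]$ by
\[
[U]_v[E]=\sum_iv^{-i}[\gr_i^{\mathrm m}(U\otimes E)]\qquad(E\text{ simple}).
\]
It commutes with the involution and depends only on $H$ and $U$. For connected $H$, it describes the action of a Bernstein central element on the Kazhdan--Lusztig basis of a quotient of the affine Hecke algebra, by \cite{Gai,Bez}.

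Given $\mc L=\mc L(\varphi,\tau)$, put $c_0=[\IC(\varphi,\tau)]$. For $n\ge1$, let $c_n$ be the unique element of $K[v^{\pm1}]$ that is fixed by the involution and satisfies
\begin{equation}\label{eq:rec}
\sum_{j=0}^n(-v)^j\,[\Sym^jV^*]_v\,c_{n-j}\in vK[v].
\end{equation}
Set $c(\mc L)=\sum_nc_n$, and extend $c$ additively to semisimple objects, ignoring shifts.

\begin{theorem}\label{thm:III}
Let $\mc L=\mc L(\varphi,\tau)$, and let $U$ be a representation of $H$ of a single height, such as a height component of a representation of $\wh G$.
\begin{itemize}
\item The coefficients of $c_n$ are nonnegative, and $c_n|_{v=1}=[L_n]$ (Theorem \ref{thm:char}).
\item The unipotent part of Frobenius on the Hecke translate $U\otimes\mc L$ has a monodromy filtration with semisimple graded pieces. They are determined by
\[
\sum_iv^{-i}\,c\bigl(\gr_i^{\mathrm m}(U\otimes\mc L)\bigr)=[U]_v\,c(\mc L)
\]
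(Theorem \ref{thm:hecke}).
\item The multiplicity of $\mc L(\varphi,\tau')$ in $U\otimes\mc L$ is that of $\tau'$ in $U|_{S_\varphi}\otimes\tau$. All other constituents belong to proper degenerations of $\varphi$ (Theorem \ref{thm:hecke}).
\end{itemize}
\end{theorem}

Thus a rule of the same shape as the Kottwitz conjecture holds to leading order for every irreducible representation on every stratum, and \eqref{eq:rec} computes all the lower terms.

\subsection{Some perspectives}

\subsubsection{Cuspidal vector bundles}
If $\varphi=\lambda$ is semisimple, $\mc L(\lambda,\tau)$ is a shift of the vector bundle $\tau\otimes\mc O_V$ on $V/H$. By Theorem \ref{thm:II}, it comes from a basic stratum exactly when the weights of $\tau$ lie in the closed polytope $\mc P_{\mathrm{cusp}}$ of \cite[Theorem 1.1.7]{BMK}. The cuspidal vector bundles are those with all weights in the interior. Every other irreducible representation at a basic point has a non-semisimple $\varphi$.

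\subsubsection{Koszul-perverse and hadal $t$-structures}
The idea of combining Koszul duality with perverse coherent sheaves is due to Cautis and Williams \cite{CW}. Cautis \cite{Cau} applied it to Hall categories of quivers, where he obtained a finite length heart with exact Hall products. For $\mathrm{GL}_n$, the $t$-structure of Theorem \ref{thm:I} and the exactness of Eisenstein series are in substance his, in a different language. The main new results here are Theorems \ref{thm:II} and \ref{thm:III}.

Fargues and Scholze suggested that perverse coherent sheaves should appear in \eqref{eq:CLLC} \cite[Remark I.10.3]{FS}. Hansen \cite{Han} made this precise at the trivial parameter, where $V=0$, by means of his hadal $t$-structure glued from $i_{b\sharp}$ and $i_{b!}$. Theorem \ref{thm:II} extends the spectral half of that picture to all parameters. The pieces being glued must then be shifted, by amounts that depend on the stratum and on the cuspidal support.

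\subsubsection{Representations of $p$-adic groups}
The three theorems are unconditional statements about $\Par_G$. For split $G$, one of the algebras $\End(\mc S)$ is the Iwahori--Hecke algebra \cite{BCHN}. So Theorem \ref{thm:II} describes, unconditionally, the images of all irreducible representations with Iwahori-fixed vectors under the embedding of Ben-Zvi, Chen, Helm and Nadler.

In general, $\Irr(b)$ is the set of irreducible representations of $G_b(F)$ provided that \eqref{eq:CLLC} holds and matches the generators as expected in \cite{BMK}. We do not prove this. Granting it, our results compute the cohomology of every local Shimura variety at every irreducible representation in the Grothendieck group (Remark \ref{rem:alg}). We do not determine the individual cohomology groups, and we give no closed dictionary between $(\varphi,\tau)$ and the usual enhanced $L$-parameter.

\subsection{Idea of the proofs}

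\subsubsection{Clifford modules}
We apply Koszul duality in the variable $N$ alone, in the style of \cite{Kap}. This turns $\mc C_\lambda$ into a category of modules over the Clifford algebra of the form $(\xi,u)\mapsto\langle\xi,xu\rangle$ on $V^*\oplus V$. Clifford modules in $\mc P$ have a highest weight theory with respect to the height, and this gives Theorem \ref{thm:I}.

For Theorem \ref{thm:II} we show that, in extremal weight, the constant term is right adjoint to $\Eis_P$ and also left adjoint to $\Eis_{P^\op}$. It is therefore exact. The use of polytopes and extremal weights comes from the theory of windows \cite{HL,SVdB}, on which \cite{BMK} also relies.

\subsubsection{Purity}
By \cite{AB09,Bez}, the operator $x_U$ is the monodromy of a central sheaf on the affine flag variety of the group dual to $H^\circ$. We realize $L_n$ inside the iterated vanishing cycles of an intersection complex on a Beilinson--Drinfeld family with $n$ legs. The stalk of that complex contains the Koszul complex of the Clifford module, and Gabber's theorems give Theorem \ref{thm:III}. Our models are the purity theorem of \cite{CKS,KK} and the realization of highest weight modules on configuration spaces in \cite{BFS}.

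\subsection{Guide for the reader}
Section \ref{s:notation} collects what we use from \cite{BMK} and about perverse coherent sheaves. Theorem \ref{thm:I} is proved in \S\ref{s:cliff} and \S\ref{ss:eis}, and Theorem \ref{thm:II} in \S\ref{s:irr}. Theorem \ref{thm:III} is proved in \S\ref{s:purity}, whose proofs do not use \S\ref{s:eis} or \S\ref{s:irr}.

\part{Preliminaries}

\section{Notation}\label{s:notation}
Coefficients are in $\Lambda=\overline{\Q}_\ell$, and $\Gamma$ is the absolute Galois group of $F$. Functors and $\Hom$ between complexes are derived. Graded objects obey the Koszul sign rule. The group $H$ is reductive, but may be disconnected.

\subsection{The local model}\label{ss:model}
Fix a homomorphism $w\colon\Lambda^\times\to\Q$ with $w(q)=1$, and use the finite Galois form of ${}^LG$. For some $m\geq1$, the element $\zeta=\lambda(\frob)^m$ lies in $\wh G$ and commutes with the image of $\lambda$. It is then a central semisimple element of $H$. In a representation of $H$, the eigenspace of $\zeta$ with eigenvalue $t$ has \emph{height} $w(t)/m$. This does not depend on $m$. The representation $\h$ has height $0$, and $V$ has height $1$.

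The completion of $\Par_G$ along the fiber over $\lambda$ is the unipotent loop space of $V/H$ \cite[Proposition 7.3.9]{BMK}. This is the derived stack of pairs $(g,N)$ with $(g-1)N=0$, completed along the locus where $g$ is unipotent. Write $g=\exp(x)$. Since $(e^x-1)/x$ is invertible, we obtain the completion of $Y$ along $x\in\mc N$. Here $Y=\mathrm{Spec}(A)/H$ for the dg algebra
\[
A=\mc O(\h)\otimes\Sym V^*\otimes\Sym(V^*[1]),\qquad d\epsilon_\xi=\langle\xi,xN\rangle,
\]
where $\epsilon_\xi$ is the odd generator attached to $\xi\in V^*$. Thus $\mc C=\mc C_\lambda$ is the category of coherent complexes on $Y$ supported over $\mc N$.

A cocharacter $\nu$ of $H$ determines a parabolic subgroup $P$ with Levi subgroup $M$, together with a lift of $\lambda$ to $M$. Its dual Levi subgroup is $\wh M=Z_{\wh G}(\nu)$. Up to conjugacy, every parabolic subgroup with a lift of $\lambda$ arises from some $\nu\in X_*(T)$. Put $H_P=H\cap\wh P$ and $H_M=H\cap\wh M$. Let $V_P$ and $V_M$ be the parts of $V$ of $\nu$-weight $\geq0$ and $=0$. We get correspondences
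\[
Y_M\leftarrow Y_P\rightarrow Y,\qquad \h_M/H_M\xleftarrow{\ \qq\ }\h_P/H_P\xrightarrow{\ \pp\ }\h/H.
\]
The identifications above are functorial. So by \cite[\S8.3]{BMK}, $\Eis_P$ restricts to the pull-push functor $\Eis_\nu\colon\mc C_M\to\mc C$ along the first correspondence.

\subsection{Recollections on basic and cuspidal sheaves}
Let $\CT_P$ be the right adjoint of $\Eis_P$. Write $\langle\mc S\rangle$ for the subcategory generated by $\mc S$ under colimits and shifts. We use the following results of \cite{BMK}, for $G$ and its Levi subgroups.
\begin{itemize}
\item[(B1)] (Lemma 11.1.5.) A sheaf $\mc F$ is basic if and only if $\CT_P\mc F$ has no positive $\nu$-weights, for all proper $P$ and all cocharacters $\nu$ of $Z(\wh M)^\Gamma\cap\wh G_\der$ defining $\wh P$.
\item[(B2)] (Theorems 12.1.5 and 12.3.2, Lemma 15.1.1.) A cuspidal vector bundle $\mc V_\rho$ has the form $U\otimes\mc O_V$ on $V/H$, with $U$ an irreducible representation of $H$. Let $\widetilde{\mc V}_\rho$ be the pushforward of the family of its twists by $Z(\wh G)^{\Gamma,\circ}$. The objects of $\langle\widetilde{\mc V}_\rho\rangle$ supported over a given semisimple parameter are generated by the twists $\mc V'$ lying over it. Each $\Hom(\widetilde{\mc V}_\rho,\mc V')$ is concentrated in degree $0$.
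\item[(B3)] (Corollary 17.3.2, Theorem 18.3.5.) The category $\Bas(\Par_G)$ is the orthogonal sum of categories $\langle\mc S\rangle$ with $\mc S=\Eis_P\widetilde{\mc V}_\rho$. Here $\mc V_\rho$ is a cuspidal vector bundle for $M$ whose central character has basic image in $B(G)$, and $P=G$ is allowed. The algebra $\End(\mc S)$ is concentrated in degree $0$.
\item[(B4)] (Corollary 18.3.3.) The functors $\Eis_{P_b}$ and $\Eis_{P_b^\op}$ are fully faithful on $\Bas(\Par_{M_b})^{\kappa(b_M)}$.
\end{itemize}

\subsection{Perverse coherent sheaves}
Let $\mc D$ be the category of coherent complexes on $\h/H$ supported on $\mc N$. It carries the perverse $t$-structure of \cite{AB10}, obtained as the union of those on the infinitesimal thickenings of $\mc N$. We normalize it by
\[
E\in{}^p\mc D^{\le0}\iff\codim_{\mc N}\operatorname{supp}H^i(E)\ge2i\text{ for all }i.
\]
The duality $\mathbb D_\h=\underline{\Hom}(-,\mc O)[\rk H]$ exchanges ${}^p\mc D^{\le0}$ and ${}^p\mc D^{\ge0}$. The heart $\mc P$ has finite length and is stable under tensoring with representations of $H$. Its simple objects are the intermediate extensions $\IC(\varphi,\tau)$ of irreducible equivariant vector bundles on nilpotent orbits. Since $\zeta$ acts trivially on $\h$, the categories $\mc D$ and $\mc P$ are direct sums over heights.

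For $E\in\mc D$, let $\Pi(E)\subset X^*(T)_\Q$ be the convex hull of the weights of the derived fiber $E|_0$. Let $W_H=N_H(T)/Z_H(T)$.

\begin{lemma}\label{lem:ind}
Let $E\in\mc D_M$, let $U$ be a representation of $H_P$, and put $E'=\pp_*(U\otimes\qq^*E)$.
\begin{enumerate}
\item If $E$ is perverse, so is $E'$.
\item A $W_H$-stable convex set containing $\Pi(U\otimes E)$ contains $\Pi(E')$.
\end{enumerate}
\end{lemma}

\begin{proof}
After filtering $U$, we may assume that it comes from $H_M$ and absorb it into $E$.

(1) Let $O\subset\mc N$ and $O_M\subset\mc N_M$ be orbits. The fibers of $\pp$ over $O$ meet $\qq^{-1}(O_M)$ in dimension at most $\frac12(\codim O-\codim O_M)$ \cite[Proposition 1.2]{Lus}. As $\qq$ is flat, it follows that $\pp_*\qq^*$ is right $t$-exact. The three adjoint quotient stacks have trivial dualizing complexes. Hence $\pp^!=\pp^*$, and $\pp_*\qq^*$ commutes with duality.

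(2) By base change, $E'|_0$ is filtered by shifts of $R\Gamma(H/H_P,E|_0\otimes\Omega^j)$. Treating the components of $H/H_P$ separately, we may assume that $H$ is connected. Choose positive roots so that those of the unipotent radical of $H_P$ are negative, and let $\varrho$ be their half-sum. If $\beta$ is a weight of $\Omega^j$, then $\varrho+\beta\in\operatorname{conv}(W_H\varrho)$. Let $C$ be the given convex set. By Bott's theorem, each highest weight $\mu$ of the cohomology satisfies $\mu+\varrho\in C+\operatorname{conv}(W_H\varrho)$. So $\langle\nu',\mu\rangle\le\max_C\nu'$ for all dominant cocharacters $\nu'$, which gives $\operatorname{conv}(W_H\mu)\subset C$.
\end{proof}

\part{Clifford modules on the stack of \texorpdfstring{$L$}{L}-parameters}

\section{The \texorpdfstring{$t$}{t}-structure}\label{s:cliff}

\subsection{Koszul duality in the monodromy variable}
Let $\Cl$ be the graded $\mc O(\h)$-algebra generated by $\mathsf V=V[-1]\oplus V^*[1]$, with relations
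\[
uu'+u'u=0,\qquad\xi\xi'+\xi'\xi=0,\qquad\xi u+u\xi=\langle\xi,xu\rangle
\]
for $u,u'\in V$ and $\xi,\xi'\in V^*$. It is finite free over $\mc O(\h)$, and its cohomological degree equals its height. All modules below are $H$-equivariant dg modules.

Choose dual bases $u_i\in V$ and $N^i\in V^*$. For a $\Cl$-module $X$ put
\[
\Psi(X)=\Bigl(\Sym V^*\otimes X,\ d_X+\sum_iN^i\otimes u_i\Bigr).
\]
The third relation says that this is an $A$-module on which $\epsilon_\xi$ acts as $\xi$. The $(A,\Cl)$-bimodule $\mathsf E=\Psi(\Cl)$ is the Koszul complex $A\otimes\Sym(V[-1])$ on the functions $N^i$. For an $A$-module $\mc F$ put
\[
\Phi(\mc F)=\underline{\Hom}_A(\mathsf E,\mc F).
\]
This is a $\Cl$-module whose underlying complex is $\mc F\otimes^L_{\Sym V^*}\Lambda$.

\begin{proposition}\label{prop:koszul}
The functor $\Phi$ is an equivalence from $\mc C$ to the derived category of $\Cl$-modules with underlying complex in $\mc D$. For every $X$, we have $\Phi\Psi(X)\simeq X$.
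\end{proposition}

\begin{proof}
The augmentation $\Phi\Psi(X)\to X$ is a quasi-isomorphism, since the terms of $\Psi(X)$ are free over $\Sym V^*$. The natural $\Cl$-linear map $X\to\Phi\Psi(X)$ is a section of it. This proves the last assertion.

The functor $\Phi$ preserves colimits and has the left adjoint $\mathsf E\otimes^L_\Cl-$. The unit is an isomorphism on free modules, hence on all modules. So for any $\mc F$, the cone $\mc F''$ of the counit is killed by $\Phi$. Full faithfulness on $\mc C$ follows if $\Hom(\mc F'',\mc F')=0$ for coherent $\mc F'$.

Let $\mathfrak m$ be the augmentation ideal of $\Sym V^*$. The heights of $\mc F'$ are bounded above, and those of $\mathfrak m^k$ are at most $-k$. So $\mc F'$ is the limit, in the equivariant category, of the objects $\mc F'\otimes^L_{\Sym V^*}\Sym V^*/\mathfrak m^k$. Each of them is a finite extension of objects $\underline{\Hom}_A(\mathsf E,\mc F')\otimes U$. There are no maps from $\mc F''$ to these, because $\mc F''\otimes_A\mathsf E$ is a twist of $\Phi(\mc F'')=0$.

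Clearly $\Phi(\mc F)\in\mc D$ for $\mc F\in\mc C$. Conversely, let $X$ have underlying complex in $\mc D$. Since $\Cl$ is noetherian, we may assume that $X$ is finitely generated over $\mc O(\h)$. Then $\Psi(X)$ is coherent. As a complex over $\h\times V$, it has a finite filtration with pieces $\Sym V^*\otimes X_s$, where $X_s$ is the part of height $s$. So it is supported over $\mc N$.
\end{proof}

\subsection{The hearts}

\begin{definition}
For $a\in\Q$, let $\mc A(a)=\mc A_\lambda(a)$ consist of the $\mc F\in\mc C$ such that $\Phi(\mc F)_s\in\mc P[-s-a]$ for every height $s$. If $s+a\notin\Z$, this means that $\Phi(\mc F)_s=0$.
\end{definition}

By a \emph{Clifford module in $\mc P$} we mean an object $X=\bigoplus_sX_s$ of $\mc P$ with maps $V\otimes X_s\to X_{s+1}$ and $V^*\otimes X_s\to X_{s-1}$ that satisfy the relations of $\Cl$. The category $\mc C$ is a direct sum according to the class of the heights in $\Q/\Z$.

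\begin{proposition}\label{prop:t}
The category $\mc A(a)$ is the heart of a bounded $t$-structure on the summand of $\mc C$ with heights in $-a+\Z$. It is equivalent to the category of Clifford modules in $\mc P$ with these heights, and so has finite length. If $U$ has height $s$, then $U\otimes\mc A(a)\subset\mc A(a-s)$. The duality $\mathbb D=\underline{\Hom}(-,\mc O_Y)$ maps $\mc A(a)$ to $\mc A(\rk H-a)$.
\end{proposition}

\begin{proof}
Shift the perverse $t$-structure on the part of $\mc D$ of height $s$ by $s+a$. Degree and height agree on $\Cl$, so $\Cl\otimes-$ is $t$-exact for the shifted $t$-structure. Hence the $t$-structure lifts to $\Cl$-modules, and its heart consists of the modules in the heart. Now apply Proposition \ref{prop:koszul}. The assertion on $U$ holds because $\Phi$ commutes with $U\otimes-$.

The dual of $A$ over $\mc O(\h\times V)$ is $A\otimes\det V[-\dim V]$. Therefore
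\begin{equation}\label{eq:dual}
\Phi(\mathbb D\mc F)\simeq\mathbb D_\h(\Phi\mc F)\otimes\det V^*[\dim V-\rk H]
\end{equation}
in $\mc D$, which gives the last assertion.
\end{proof}

\subsection{Simple objects}
Let $E\in\mc P$ have a single height $s$. Put
\[
\Delta(E)=\Cl\otimes_{\mc O(\h)\otimes\wedge V}E,\qquad\nabla(E)=\underline{\Hom}_{\mc O(\h)\otimes\wedge V^*}(\Cl,E),
\]
where $V$, respectively $V^*$, acts on $E$ by zero. Both have the component $\ext^kV^*\otimes E$ in height $s-k$. We have $\Psi\Delta(E)=A\otimes_{\mc O(\h)}E=\varpi^*E$, and $\Psi\nabla(E)$ is the Koszul resolution of $z_*E$. So both objects lie in $\mc A(-s)$.

The natural map $\varpi^*E\to z_*E$ corresponds to the map $\Delta(E)\to\nabla(E)$ that is the identity in height $s$. By the Clifford relations, in height $s-k$ it is, up to sign, the exterior power $\ext^kx$ of the endomorphism $x$ of $V^*$. Let $L(E)=\bigoplus_kL_k(E)$ be its image.

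\begin{proposition}\label{prop:simple}
The map $E\mapsto L(E)$ is a bijection from the simple objects of $\mc P$ to the simple Clifford modules in $\mc P$.
\end{proposition}

\begin{proof}
A simple $E$ has a single height $s$. The module $\Delta(E)$ is generated by $E$, so its proper submodules vanish in height $s$. Hence it has a unique simple quotient. In $\nabla(E)$ the space $V$ acts by contraction, and $\ext^kV^*\to V^*\otimes\ext^{k-1}V^*$ is split injective for $k>0$. So every nonzero submodule of $\nabla(E)$ contains $E$, and $L(E)$ is simple. We recover $E$ as its part of greatest height. Conversely, let $X$ be simple, and let $E$ be a simple subobject of its part of greatest height. Then $V$ kills $E$, so $X$ is a quotient of $\Delta(E)$.
\end{proof}

The object $\mc L(\varphi,\tau)$ of the introduction corresponds to $L(\IC(\varphi,\tau))$. Duality, which stands for the Aubert--Zelevinsky involution, is easy to describe in these labels.

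\begin{corollary}
Let $\varphi$ correspond to $x\in\mc N$, and let $V^x$ be the kernel of $x$ on $V$. Then $\mathbb D\mc L(\varphi,\tau)$ is a shift of $\mc L(\varphi,\tau^*\otimes\det(V^x)^{-1}\otimes\det\h)$.
\end{corollary}

\begin{proof}
By adjunction, $\ext^kV^*\otimes\IC(\varphi,\tau)$ has no nonzero subobject supported on the boundary of the orbit. So the last nonzero $L_k$ has $k=\dim V/V^x$, and its fiber at $x$ is $\det(V/V^x)^{-1}\otimes\tau$. The orbit is symplectic, so $\mathbb D_\h$ dualizes this fiber and twists it by $\det\h$. Now \eqref{eq:dual} gives the part of greatest height of the simple object $\mathbb D\mc L(\varphi,\tau)$.
\end{proof}

\section{Eisenstein series and constant terms}\label{s:eis}

\subsection{Exactness of Eisenstein series}\label{ss:eis}
Fix a cocharacter $\nu$ of $T$. Let $\Cl_{\ge0}\subset\pp^*\Cl$ be the subalgebra generated by the part $\mathsf V_{\ge0}$ of $\mathsf V$ of nonnegative $\nu$-weight. For $x\in\h_P$, the pairing of $\mathsf V_{>0}$ with $\mathsf V_{\ge0}$ is zero. So the quotient of $\Cl_{\ge0}$ by $\mathsf V_{>0}$ is $\qq^*\Cl_M$. Put
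\[
\delta_\nu=\det(V/V_P)^*[\dim V/V_P].
\]
We also write $\delta_\nu$ for the weight of this line.

\begin{proposition}\label{prop:eis}
For $\mc G\in\mc C_M$, there is a natural isomorphism of $\Cl$-modules
\[
\Phi(\Eis_\nu\mc G)\simeq\pp_*\bigl(\pp^*\Cl\otimes_{\Cl_{\ge0}}(\qq^*\Phi_M\mc G\otimes\delta_\nu)\bigr).
\]
\end{proposition}

\begin{proof}
We begin with a general remark. Let $\Cl'\subset\pp^*\Cl$ be generated by a subrepresentation $\mathsf V'\subset\mathsf V$. Filter $\pp^*\Cl$ by the number of factors outside $\mathsf V'$. The projection to the top graded piece is a map of $\Cl'$-bimodules, and it defines a perfect pairing. Thus
\begin{equation}\label{eq:frob}
\pp^*\Cl\otimes_{\Cl'}X\simeq\underline{\Hom}_{\Cl'}\bigl(\pp^*\Cl,X\otimes\det(\mathsf V/\mathsf V')\bigr),
\end{equation}
where the determinant is placed in the degree equal to its height.

Write $\mc G=\Psi_M(X)$. Take $\mathsf V'=V_P[-1]\oplus V^*[1]$, and put
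\[
X'=\Cl'\otimes_{\Cl_{\ge0}}\qq^*X=\ext V_P^*\otimes_{\wedge V_M^*}\qq^*X.
\]
The subspace $(V/V_P)^*$ acts on $X'$ by zero. So we can apply to $X'$ the functor $\Psi_P$ attached to $(H_P,V_P)$. The result is $\mc O(Y_P)\otimes_{\mc O(Y_M)}\Psi_M(X)$, which is the pullback of $\mc G$ to $Y_P$.

By \eqref{eq:frob}, the module $X''=\pp^*\Cl\otimes_{\Cl'}(X'\otimes\delta_\nu)$ is coinduced from $X'$. The counit $X''\to X'$ and the restriction $\Sym V^*\to\Sym V_P^*$ give a map $\Psi(X'')\to\Psi_P(X')$ of modules over $\pp^*A$. To see that it is a quasi-isomorphism, forget equivariance and choose a complement to $V_P$ in $V$. Then $\Psi(X'')$ is the tensor product of $\Psi_P(X')$ with the Koszul resolution of the origin in that complement. It remains to apply $\pp_*$, which commutes with $\Phi$.
\end{proof}

Write $\Pi(\mc F)=\Pi(\Phi\mc F)$. Let $Z_\nu\subset Z$ be the sum of the segments $[-\alpha,0]$ over the weights of $V_M$.

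\begin{corollary}\label{cor:eis}
The functor $\Eis_\nu$ maps $\mc A_M(a)$ to $\mc A(a)$. If $\Pi(\mc G)\subset\chi+Z_\nu$, then $\Pi(\Eis_\nu\mc G)\subset Z+\operatorname{conv}(W_H\chi)$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:eis}, $\Phi(\Eis_\nu\mc G)$ has a finite filtration in $\mc D$ whose associated graded is
\begin{equation}\label{eq:grEis}
\bigoplus_j\pp_*\qq^*\bigl(\ext^j(V/V_M)^*[j]\otimes\Phi_M\mc G\bigr).
\end{equation}
The factor $\ext^j(V/V_M)^*[j]$ has degree and height $-j$. Both claims follow from Lemma \ref{lem:ind}.
\end{proof}

\subsection{Second adjointness in extremal weight}
Write $\sigma^*$ for restriction to $\h_M/H_M$, where sheaves split according to $\nu$-weights. The following lemma is standard \cite{HL}.

\begin{lemma}\label{lem:baric}
Let $E_1,E_2$ be perfect complexes on $\h_P/H_P$. Suppose that $\sigma^*E_1$ has $\nu$-weights $\ge m$ and $\sigma^*E_2$ has $\nu$-weights $\le m$. Then $\Hom(E_1,E_2)\simeq\Hom(\sigma^*E_1,\sigma^*E_2)$.
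\end{lemma}

\begin{proof}
Put $E=E_1^\vee\otimes E_2$. The ring $\mc O(\h_P)$ has weights $\le0$, with $\mc O(\h_M)$ in weight $0$. By the graded Nakayama lemma, the complex of modules underlying $E$ has weights $\le0$, and its part of weight $0$ is that of $\sigma^*E$. The Lie algebra cochains of the unipotent radical of $H_P$ have negative weights in positive degrees. So the $H_P$-cohomology of $E$ is the $H_M$-invariant part of $\sigma^*E$.
\end{proof}

For $\mc F\in\mc C$, the complex $\sigma^*\Phi\mc F\otimes\delta_\nu^{-1}$ is a module over $\Cl_M\subset\sigma^*\Cl$. Let $\res^k_\nu\mc F\in\mc C_M$ correspond under $\Phi_M$ to its summand of $\nu$-weight $k$. Let $\mc C^{\nu\le k}$ be the subcategory on which $\res^{k'}_\nu$ vanishes for all $k'>k$.

A nonzero object of $\mc D_M$ has a nonzero fiber at $0$. Moreover, the face of $Z$ on which $\nu$ is maximal is $\delta_\nu+Z_\nu$. Therefore
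\begin{equation}\label{eq:window}
\mc F\in\mc C^{\nu\le k}\iff\max\nolimits_{\Pi(\mc F)}\nu\le k+\max\nolimits_Z\nu .
\end{equation}

\begin{proposition}\label{prop:adj}
Let $\mc F\in\mc C^{\nu\le k}$, and let $\mc G\in\mc C_M$ have $\nu$-weight $k$. There are natural isomorphisms
\[
\Hom(\Eis_\nu\mc G,\mc F)\simeq\Hom(\mc G,\res_\nu^k\mc F),\qquad
\Hom(\mc F,\Eis_{-\nu}\mc G)\simeq\Hom(\res_\nu^k\mc F,\mc G).
\]
\end{proposition}

\begin{proof}
Put $X_1=\qq^*\Phi_M\mc G\otimes\delta_\nu$ and $X_2=\pp^*\Phi\mc F$. By Proposition \ref{prop:eis} and the equality $\pp^!=\pp^*$,
\[
\Hom(\Eis_\nu\mc G,\mc F)=\Hom_{\Cl_{\ge0}}(X_1,X_2)=\operatorname{Tot}\Hom(\Cl_{\ge0}^{\otimes\bullet}\otimes X_1,X_2).
\]
The bundle $\sigma^*\Cl_{\ge0}$ has weights $\ge0$, with $\Cl_M$ in weight $0$. So by Lemma \ref{lem:baric}, restriction identifies this bar complex term by term with $\Hom(\Cl_M^{\otimes\bullet}\otimes\sigma^*X_1,\sigma^*X_2)$. This proves the first isomorphism.

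For the second, work with the opposite parabolic subgroup. We have $\delta_{-\nu}\otimes\det(\mathsf V/\mathsf V_{\le0})=\delta_\nu$. By \eqref{eq:frob}, $\Phi(\Eis_{-\nu}\mc G)$ is therefore the pushforward of the module coinduced from the $\Cl_{\le0}$-module $\qq^*\Phi_M\mc G\otimes\delta_\nu$. Hence
\[
\Hom(\mc F,\Eis_{-\nu}\mc G)=\Hom_{\Cl_{\le0}}(\pp^*\Phi\mc F,\qq^*\Phi_M\mc G\otimes\delta_\nu).
\]
Now apply Lemma \ref{lem:baric} for $-\nu$ to the bar complex in the same way.
\end{proof}

Thus, for $\mc F\in\mc C^{\nu\le k}$, the part of $\CT_P\mc F$ of weight $k$ over the given lift of $\lambda$ is $\res_\nu^k\mc F$. In particular, $\mc F\in\mc C^{\nu\le k}$ if and only if this constant term has no weights greater than $k$.

\begin{corollary}\label{cor:res}
\begin{enumerate}
\item The functor $\res^k_\nu$ maps $\mc C^{\nu\le k}\cap\mc A(a)$ to $\mc A_M(a)$.
\item An object lies in $\mc C^{\nu\le k}$ if and only if all simple constituents of its cohomology objects do.
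\end{enumerate}
\end{corollary}

\begin{proof}
(1) Both $\Eis_\nu$ and $\Eis_{-\nu}$ are $t$-exact. By Proposition \ref{prop:adj}, $\res^k_\nu\mc F$ admits no nonzero map from an object in negative degrees and none to an object in positive degrees.

(2) Let $\mc F\in\mc C^{\nu\le k}$ be nonzero. Take the least $k'$ such that all its constituents lie in $\mc C^{\nu\le k'}$. By (1), $\res_\nu^{k'}$ is $t$-exact on the triangulated category that they generate. It is nonzero on one of them, so $\res^{k'}_\nu\mc F\neq0$ and $k'\le k$. The converse is clear.
\end{proof}

\part{Simple coherent sheaves}

\section{The sheaves of irreducible representations}\label{s:irr}

\subsection{Basic strata}\label{ss:basic}

\begin{proposition}\label{prop:basic}
An object $\mc F\in\mc C$ is basic if and only if $\Pi(\mc F)\subset Z$. This holds if and only if all its simple constituents are basic. If $\mc F$ is basic, then $\res^0_\nu\mc F$ is basic for $M$.
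\end{proposition}

\begin{proof}
By (B1) and Proposition \ref{prop:adj}, $\mc F$ is basic exactly when it lies in $\mc C^{\nu\le0}$ for all $\nu\in X_*(T)$. The first two claims follow from \eqref{eq:window} and Corollary \ref{cor:res}. The weights of $\res^0_\nu\mc F$ lie in the face $\delta_\nu+Z_\nu$ translated by $-\delta_\nu$. So the last claim follows from the first one, applied to $M$.
\end{proof}

Let $\mc S=\Eis_P\widetilde{\mc V}_\rho$ be as in (B3), and put $\mc H=\End(\mc S)$. The functor $\Hom(\mc S,-)$ is an equivalence from $\langle\mc S\rangle$ to the derived category of right $\mc H$-modules, with inverse $-\otimes^L_{\mc H}\mc S$. Since $\mc S$ is coherent, $\mc H$ is finite over the ring of functions on the coarse moduli space of $\Par_G$. So every simple module is finite-dimensional and is supported at one semisimple parameter $\lambda$.

\begin{theorem}\label{thm:basic}
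There is an $a_0\in\Q$ such that $\Hom(\mc S,-)$ identifies $\langle\mc S\rangle\cap\mc A_\lambda(a_0)$ with the category of finite-dimensional $\mc H$-modules supported at $\lambda$. This is a Serre subcategory of $\mc A_\lambda(a_0)$, and it contains a shift of every simple object of $\mc C_\lambda$ lying in $\langle\mc S\rangle$.
\end{theorem}

\begin{proof}
We may assume that some twist of $\mc V_\rho$ lies over a lift of $\lambda$, since otherwise both categories are zero.

\emph{Step 1: the number $a_0$.} Such a twist has the form $U\otimes\mc O_{V_M}$. It corresponds under $\Phi_M$ to the skyscraper sheaf $U$ at $0\in\h_M$. So it is a simple object of $\mc A_M(a_0)$, where
\[
a_0=-\operatorname{height}(U)-\tfrac12\dim\mc N_M.
\]
Twisting further by $t\in Z(\wh M)^{\Gamma,\circ}$ changes the height by $w(\chi(t))$, where $\chi$ is the central character. Since $\chi$ has basic image in $B(G)$, a multiple of $\chi$ extends to a $\Gamma$-invariant character of $\wh G$. If both twists lie over $\lambda$, that character is trivial on $t$. Thus $a_0$ is the same for all twists over $\lambda$.

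\emph{Step 2: exactness.} Let $\mc F\in\mc A(a)$ be basic. Choose a cocharacter $\nu$ of $Z(\wh M)^\Gamma\cap\wh G_\der$ defining $\wh P$. Then $\langle\nu,\chi\rangle=0$, so Proposition \ref{prop:adj} gives
\[
\Hom(\mc S,\mc F)=\bigoplus_{\lambda_M}\Hom(\widetilde{\mc V}_\rho,\res^0_\nu\mc F),
\]
where the sum is over the lifts of $\lambda$. Each $\res^0_\nu\mc F$ is basic and lies in $\mc A_M(a)$. By (B3) for $M$, only its direct summand $\mc G$ in $\langle\widetilde{\mc V}_\rho\rangle$ contributes. By (B2), $\mc G$ lies in the thick subcategory generated by the simple objects of Step 1. So $\mc G=0$ unless $a-a_0\in\Z$, and in that case $\mc G[a-a_0]$ is an iterated extension of twists of $\mc V_\rho$. By (B2) again, $\Hom(\mc S,\mc F)$ is concentrated in degree $a-a_0$.

By Proposition \ref{prop:basic} and (B3), an object of $\mc C$ lies in $\langle\mc S\rangle$ if and only if all its simple constituents do. This proves the last sentence of the theorem. It also follows that $\Hom(\mc S,-)$ is an exact fully faithful functor from $\langle\mc S\rangle\cap\mc A(a_0)$ to finite-dimensional modules supported at $\lambda$.

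\emph{Step 3: essential surjectivity.} The ring $R=\mc O(Z(\wh M)^{\Gamma,\circ})$ acts on $\widetilde{\mc V}_\rho$, and hence on $\mc S$. Functions on the coarse moduli space act through a finite map to $R$. Let $\mathfrak m_\lambda$ be the maximal ideal of $\lambda$, and let $k\geq 1$. The object $R/\mathfrak m_\lambda^kR\otimes_R^L\mc S$ is the Eisenstein series of an iterated extension of twists of $\mc V_\rho$ over $\lambda$. By Step 1 and Corollary \ref{cor:eis}, it lies in $\langle\mc S\rangle\cap\mc A(a_0)$. Its image $R/\mathfrak m_\lambda^kR\otimes^L_R\mc H$ is in degree $0$ by Step 2, so it equals $\mc H/\mathfrak m_\lambda^k\mc H$. Every finite-dimensional module supported at $\lambda$ is the cokernel of a map between finite sums of these modules.
\end{proof}

Every simple basic object lies in exactly one $\langle\mc S\rangle$. So $\pi\mapsto\mc F_\pi$ is a bijection from $\coprod_{b\text{ basic}}\Irr(b)$ to the simple basic objects up to shift. Together with Proposition \ref{prop:basic}, this proves the first part of Theorem \ref{thm:II}.

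\subsection{Non-basic strata}\label{ss:nonbasic}
Identify $X^*(T)_\Q$ with $X_*(T)_\Q$ by the Killing form $(\,,\,)$ of $\wh G_\der$. Given $\chi\in X^*(T)_\Q$, let $\nu$ be a cocharacter that is a positive multiple of $\chi$, and let $P\supset M$ be the associated subgroups. By the definition of the Killing form, $\chi$ is the restriction of a rational character of $\wh M$, and this character is strictly $P$-dominant.

A \emph{standard datum} is a pair $(\chi,\mc L_M)$ in which $\mc L_M$ is a simple object of $\mc A_M(a)$ with $\Pi(\mc L_M)\subset\chi+Z_\nu$. By Proposition \ref{prop:basic} for $M$, the inclusion says that $\mc L_M$ is basic and that $(Z(\wh M)^\Gamma\cap\wh G_\der)^\circ$ acts on it by $\chi$. Conjugating $(P,M)$ to a standard pair, we obtain an element $b\in B(G)$ from the central character, a lift of $\lambda$ to $M_b$, and a simple basic object over that lift. This construction is reversible. By \S\ref{ss:basic}, standard data up to $H$-conjugacy and shift are therefore the same as pairs $(b,\pi)$ with $\pi\in\Irr(b)$ lying over $\lambda$.

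\begin{theorem}\label{thm:nonbasic}
For a standard datum $(\chi,\mc L_M)$, the object $\Eis_\nu\mc L_M$ has a unique simple quotient, which is the unique simple subobject of $\Eis_{-\nu}\mc L_M$. Every simple object of $\mc A(a)$ arises in this way from a standard datum, unique up to $H$-conjugacy.
\end{theorem}

\begin{proof}
Let $\mathsf B$ be the closed ball of radius $|\chi|$. The face of $Z+\mathsf B$ on which $\nu$ is maximal is $\delta_\nu+Z_\nu+\chi$. Put $\res=\res_\nu^{\langle\nu,\chi\rangle}$. By Corollary \ref{cor:res}, the objects $\mc F\in\mc A(a)$ with $\Pi(\mc F)\subset Z+\mathsf B$ form a Serre subcategory on which $\res$ is exact. For such $\mc F$, we have $\Pi(\res\mc F)\subset\chi+Z_\nu$.

By Corollary \ref{cor:eis}, both $\Eis_{\pm\nu}\mc L_M$ lie in this subcategory. So $\res\Eis_{\pm\nu}\mc L_M$ is basic. It has the same central character as $\mc L_M$, because $Z(\wh M)^\Gamma$ is generated by $Z(\wh G)^\Gamma$ and $(Z(\wh M)^\Gamma\cap\wh G_\der)^\circ$. Proposition \ref{prop:adj}, (B4) and the Yoneda lemma now give
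\[
\res\Eis_{\nu}\mc L_M\simeq\mc L_M\simeq\res\Eis_{-\nu}\mc L_M .
\]
Hence each of the two Eisenstein series has exactly one constituent, counted with multiplicity, that is not killed by $\res$. By adjunction, $\res$ kills no nonzero quotient of $\Eis_\nu\mc L_M$ and no nonzero subobject of $\Eis_{-\nu}\mc L_M$. So there are a unique simple quotient $\mc J$ and a unique simple subobject $\mc J'$, and $\res\mc J\simeq\mc L_M\simeq\res\mc J'$. The second isomorphism gives a nonzero map $\Eis_\nu\mc L_M\to\mc J'$. Thus $\mc J\simeq\mc J'$.

For uniqueness, let $\chi\neq0$ and consider the function
\[
\chi'\longmapsto\bigl(\max\nolimits_{\Pi(\mc J)}\chi'-\max\nolimits_Z\chi'\bigr)/|\chi'| .
\]
Since $\Pi(\mc J)\subset Z+\operatorname{conv}(W_H\chi)$ and $\res\mc J\ne0$, its maximum is $|\chi|$, and it is attained exactly on the rays through $W_H\chi$. In particular, $\mc J$ is basic only if $\chi=0$. So in all cases $\mc J$ determines the orbit $W_H\chi$, and then it determines $\mc L_M=\res\mc J$.

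For existence, let $\mc J$ be any simple object. Choose a vertex $\mu$ of $\Pi(\mc J)$ at maximal distance from $Z$, and let $\mu'$ be the point of $Z$ nearest to $\mu$. The vector $\chi=\mu-\mu'$ is rational, $\Pi(\mc J)\subset Z+\mathsf B$, and $\mu$ lies on the face where $\nu$ is maximal. So $\res\mc J\ne0$. A simple subobject $\mc L_M$ of $\res\mc J$ gives a standard datum and, by adjunction, a nonzero map $\Eis_\nu\mc L_M\to\mc J$.
\end{proof}

Eisenstein series preserve the character of $Z(\wh G)^\Gamma$, and this group acts trivially on $V$. In view of Proposition \ref{prop:simple}, the proof of Theorem \ref{thm:II} is complete.

\section{Purity and the decomposition theorem}\label{s:purity}

\subsection{Recollections on central sheaves}
Let $\mathrm{Fl}$ be the affine flag variety of the split group dual to $H^\circ$, over a finite field of characteristic different from $\ell$. Gaitsgory \cite{Gai} constructs a monoidal functor $\mc Z$ from representations of $H^\circ$ to Iwahori-equivariant mixed perverse sheaves on $\mathrm{Fl}$. Convolution with $\mc Z(U)$ is exact. There are monodromy operators $n_U\colon\mc Z(U)\to\mc Z(U)(-1)$, which satisfy $n_{U\otimes U'}=n_U*1+1*n_{U'}$. We use two further facts.
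\begin{itemize}
\item[(Z1)] If $\mc B$ is pure of weight $m$, then the weight filtration of $\mc Z(U)*\mc B$ is the monodromy filtration of $n_U$, centered at $m$. Indeed, this sheaf is the nearby cycles of a pure perverse sheaf \cite{Gai}, so Gabber's theorem \cite[5.1.2]{BB} applies.
\item[(Z2)] There is an exact functor $\mathsf R$ from Iwahori-equivariant perverse sheaves to perverse coherent sheaves for $H^\circ$. It takes simple objects to simple objects or zero, and every simple object occurs. There are natural isomorphisms $\mathsf R(\mc Z(U)*\mc B)\simeq U\otimes\mathsf R(\mc B)$, compatible with tensor products, under which $n_U$ becomes $x_U$.
\end{itemize}
The functor $\mathsf R$ is a Serre quotient followed by the equivalence of \cite[Theorems 1 and 2]{Bez}, which is based on \cite{AB09}. The compatibilities are recorded in the proof of \cite[Theorem 3]{Bez}. These papers are written for simple groups, and their arguments apply unchanged to reductive ones.

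Fix a simple object $E\in\mc P$. Its restriction to $H^\circ$ is semisimple, so it is $\mathsf R(\mc B)$ for some $\mc B$ that is pure of weight $0$. Given representations $U_1,\dots,U_n$ of $H$, let $x_i$ be the endomorphism $x_{U_i}$ of $U_1\otimes\dots\otimes U_n\otimes E$. This object inherits a weight filtration. By (Z1) it is the monodromy filtration of $\sum x_i$, so it is $H$-equivariant.

All objects of $\mc P$ considered below are subquotients of such tensor products, formed using the $x_i$ and $H$-linear maps. We give them the induced filtrations, with graded pieces $\gr^W_i$. After restriction to $H^\circ$, these objects and maps come from mixed perverse sheaves. Hence the maps are strict, with $x_i$ lowering weights by $2$. The graded pieces are semisimple for $H^\circ$ \cite[5.3.8]{BBD}, and therefore for $H$. Put $\ch X=\sum_iv^{-i}[\gr^W_iX]$. Applying (Z1) to the graded pieces of $X$ gives
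\begin{equation}\label{eq:ch}
\ch(U\otimes X)=[U]_v\ch X .
\end{equation}

\subsection{Vanishing cycles with several legs}
Let $\mc X$ be an ind-scheme over $\mathbb A^n$, with coordinates $t_1,\dots,t_n$. Let $\iota$ be the inclusion of the fiber over $0$. For a mixed perverse sheaf $\mc K$ on $\mc X$ and a subset $I\subset[n]=\{1,\dots,n\}$, put
\[
\Theta_I\mc K=\theta_n\cdots\theta_1\mc K .
\]
Here $\theta_i$ is the functor of unipotent vanishing cycles along $t_i$ if $i\in I$, and of unipotent nearby cycles otherwise. Both are normalized to be exact. For $i\notin I$, there are maps
\[
\can_i\colon\Theta_I\to\Theta_{I\cup\{i\}},\qquad\var_i\colon\Theta_{I\cup\{i\}}\to\Theta_I(-1),
\]
whose composite is the $i$-th monodromy operator.

For $n=1$, the two-term complexes $\can$ and $\var$ represent $\iota^*$ and $\iota^!$. By Beilinson's construction \cite{Bei}, this holds functorially on complexes of perverse sheaves, so it can be iterated. We obtain the following descriptions.
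\begin{itemize}
\item The complex $\iota^*\mc K$ is represented by the total complex of the cube $(\Theta_I\mc K,\can)$, with $\Theta_I\mc K$ in degree $|I|-n$.
\item The complex $\iota^!\mc K$ is represented by the total complex of the cube $(\Theta_I\mc K(|I|-n),\var)$, with $\Theta_I\mc K$ in degree $n-|I|$.
\end{itemize}

The families in the next proof are those of \cite{Gai,Sal,AR}.

\begin{proposition}\label{prop:cube}
There are $\mc X\to\mathbb A^n$ with fiber $\mathrm{Fl}$ over $0$, and a perverse sheaf $\mc K$ on $\mc X$ that is pure of weight $n$, such that
\[
\mathsf R(\Theta_I\mc K)=(U_1\otimes\dots\otimes U_n\otimes E)\big/\ker\textstyle\prod_{i\in I}x_i
\]
compatibly with weight filtrations. The maps $\can_i$ are the projections, and $\var_i$ is induced by $x_i$.
\end{proposition}

\begin{proof}
Consider the group scheme over $\mathbb A^1$ that is constant away from $0$ and Iwahori at $0$. Its affine Grassmannian over $\mathbb A^1$ has fiber $\mathrm{Fl}$ over $0$. Over $\mathbb G_m$ it carries the Satake sheaves $\mathrm{Sat}(U)$, which are perverse and pure of weight $1$. Their nearby cycles are the $\mc Z(U)$.

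Let $\mc X$ classify tuples $(t_i)$ together with a torsor trivialized away from $\{t_1,\dots,t_n,0\}$. Let $\widetilde{\mc X}$ classify chains of successive modifications of the trivial torsor at $t_1,\dots,t_n,0$. The map $f\colon\widetilde{\mc X}\to\mc X$ is ind-proper. Write $j$ for the inclusion of the locus where all $t_i$ are nonzero, in any of these spaces. On that locus put
\[
\mc K^\circ=f_*\bigl(\mathrm{Sat}(U_1)\mathbin{\widetilde\boxtimes}\cdots\mathbin{\widetilde\boxtimes}\mathrm{Sat}(U_n)\mathbin{\widetilde\boxtimes}\mc B\bigr).
\]
This is the exterior product of a fusion product with $\mc B$, so it is perverse and pure of weight $n$. The same holds for $\mc K=j_{!*}\mc K^\circ$ by Gabber's purity theorem \cite[5.3.2]{BBD}.

Let $?$ be $!$ or $*$. Locally in the smooth topology, the twisted product is an exterior product, and $t_i$ is a function on the $i$-th factor alone. The functors $j_?$ and $\theta_i$ commute with proper pushforward, smooth pullback and exterior products. Therefore
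\[
\Theta_I(j_?\mc K^\circ)=\theta_1j_?\mathrm{Sat}(U_1)*\cdots*\theta_nj_?\mathrm{Sat}(U_n)*\mc B,
\]
and $\can_i$ and $\var_i$ act on the $i$-th factor. In one variable, $\can$ is an isomorphism on a $!$-extension, and $\var$ is an isomorphism on a $*$-extension. So all $\can_i$ are isomorphisms for $j_!\mc K^\circ$, and all $\var_i$ are isomorphisms for $j_*\mc K^\circ$.

The sheaf $\mc K$ is the image of the map of perverse sheaves $j_!\mc K^\circ\to j_*\mc K^\circ$, and the $\Theta_I$ are exact. Hence $\Theta_\varnothing\mc K=\mc Z(U_1)*\cdots*\mc Z(U_n)*\mc B$, with $i$-th monodromy operator $n_{U_i}$. Moreover, for $\mc K$ all $\can_i$ are surjective and all $\var_i$ are injective. So $\Theta_I\mc K$ is the quotient of $\Theta_\varnothing\mc K$ by the kernel of $\prod_{i\in I}n_{U_i}$. Now apply (Z2).
\end{proof}

\subsection{The character formula}
Take $U_1=\dots=U_n=V^*$. The symmetric group $\mathfrak S_n$ acts on the cube of Proposition \ref{prop:cube}, preserving the filtrations. The sign component of $\mathsf R(\Theta_{[n]}\mc K)$ is
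\[
(\ext^nV^*\otimes E)/\ker\ext^nx=L_n(E).
\]
Under this identification, $\can$ gives the action $V^*\otimes L_{n-1}(E)\to L_n(E)$. Up to a nonzero scalar, $\var$ gives the map $L_n(E)\to V^*\otimes L_{n-1}(E)$ adjoint to the action of $V$. Indeed, $V^*$ acts on $\Delta(E)$ by exterior multiplication, and $u\in V$ acts by contraction with $xu$.

\begin{theorem}\label{thm:char}
The elements $c_n$ defined by \eqref{eq:rec} satisfy $c_n=v^n\ch L_n(E)$.
\end{theorem}

\begin{proof}
Put $c'_n=v^n\ch L_n(E)$. Then $c'_0=c_0$. Let $n\ge1$. The total complex of the cube $(\mathsf R\Theta_I\mc K,\can)$ has terms $\mathsf R\Theta_I\mc K\otimes\det(\Lambda^I)$. Its $\mathfrak S_n$-invariant summand $C^\bullet$ therefore has terms
\[
C^{-j}=\Sym^jV^*\otimes L_{n-j}(E).
\]
As $\mc K$ is pure of weight $n$, the sheaf ${}^pH^{-j}\iota^*\mc K$ has weights $\le n-j$ \cite[5.1.14, 5.4.1]{BBD}. So $v^n\ch H^{-j}(C^\bullet)\in v^jK[v]$. Also $H^0(C^\bullet)=0$, since $\can$ is surjective. Taking Euler characteristics and using \eqref{eq:ch}, we get
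\[
\sum_j(-v)^j[\Sym^jV^*]_v\,c'_{n-j}\in vK[v].
\]
Similarly, ${}^pH^j\iota^!\mc K$ has weights $\ge n+j$, and it vanishes for $j=0$. The term of degree $j$ of the second total complex carries the twist $(-j)$, which multiplies $\ch$ by $v^{-2j}$. Hence
\[
\sum_j(-v)^{-j}[\Sym^jV^*]_v\,c'_{n-j}\in v^{-1}K[v^{-1}].
\]
Suppose inductively that $c'_0,\dots,c'_{n-1}$ are fixed by the involution. Then both conditions remain true when $c'_n$ is replaced by its image $\overline{c'_n}$. So $c'_n-\overline{c'_n}$ lies in $vK[v]\cap v^{-1}K[v^{-1}]=0$. Thus the $c'_n$ satisfy the conditions that define the $c_n$.
\end{proof}

In particular $c_n=0$ for $n>\dim V$. The part of $c(\mc L(\varphi,\tau))$ of greatest height is $[\IC(\varphi,\tau)]$. So these elements are linearly independent over $\Z[v^{\pm1}]$.

\subsection{Hecke operators}

\begin{theorem}\label{thm:hecke}
Let $E=\IC(\varphi,\tau)$, and let $U$ have a single height. The Clifford modules $X^i=\gr^{\mathrm m}_i(U\otimes L(E))$ attached to $x_U$ are semisimple, and
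\[
\sum_iv^{-i}c(X^i)=[U]_v\,c(L(E)).
\]
The multiplicity of $L(\IC(\varphi,\tau'))$ in $U\otimes L(E)$ is that of $\tau'$ in $U\otimes\tau$. All other constituents are supported on the boundary of the orbit.
\end{theorem}

\begin{proof}
The operator $x_U$ commutes with $\Cl$. So $X^i$ is a Clifford module, with height components $X^i_n=\gr^{\mathrm m}_i(U\otimes L_n(E))$. Let $B^i_n\subset X^i_n$ be the largest subobject killed by $V$. We claim that
\begin{equation}\label{eq:split}
X^i_n=B^i_n\oplus V^*\cdot X^i_{n-1},\qquad B^i_n\text{ is pure of weight }n+i.
\end{equation}

Apply Proposition \ref{prop:cube} to the $n+1$ representations $U,V^*,\dots,V^*$, with coordinates $t_0,\dots,t_n$. Let $\mc K^i$ be the $i$-th graded piece of the monodromy filtration on the nearby cycles of $\mc K$ along $t_0$. It lives over $\mathbb A^n$, and it is pure of weight $n+i$ by Gabber's theorem. Exact functors preserve monodromy filtrations. So $X^i_n$ is the sign component of $\mathsf R(\Theta_{[n]}\mc K^i)$, and $\can$ and $\var$ give the Clifford action as before.

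Since $\mc K^i$ is pure, it splits as $\iota_*\mc B'\oplus\mc K'$, where $\mc K'$ has no subobject or quotient supported over $0$ \cite[5.3.11]{BBD}. The cube of $\iota_*\mc B'$ is $\mc B'$ at the vertex $[n]$ and zero elsewhere. For $\mc K'$, we have ${}^pH^0\iota^*\mc K'=0={}^pH^0\iota^!\mc K'$. This says that the images of the $\can_k$ span $\Theta_{[n]}\mc K'$, and that the $\var_k$ have no common kernel there. Hence
\[
\Theta_{[n]}\mc K^i=\bigcap_k\ker\var_k\ \oplus\ \sum_k\im\can_k,
\]
and the first summand is $\mc B'$. Applying $\mathsf R$ and taking sign components proves \eqref{eq:split}.

Being pure, $B^i_n$ is semisimple. By \eqref{eq:split} and induction on $n$, the $B^i_n$ generate $X^i$. Let $E'\subset B_n^i$ be simple. The submodule that it generates is a quotient of $\Delta(E')$. By \eqref{eq:split}, this submodule has no nonzero subobject killed by $V$ in heights below that of $E'$. So it is the simple module $L(E')$. It follows that
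\[
X^i=\bigoplus_nL(B^i_n),
\]
which is semisimple.

The surjection $\bigoplus_n\ext^{m-n}V^*\otimes B^i_n\to X^i_m$ is strict. So the weight filtration of the summand $L_{m-n}(B^i_n)$ is the one used in Theorem \ref{thm:char}, raised by $n+i$. Therefore
\[
v^m\ch X^i_m=v^{-i}\sum_nc_{m-n}(L(B^i_n)).
\]
On the other hand, $\sum_iv^m\ch X^i_m=[U]_v\,c_m(L(E))$ by \eqref{eq:ch}. Summing over $m$ gives the formula.

Finally, all constituents are supported on the closure of the orbit of the element $x$ attached to $\varphi$. Restriction to the orbit sends $L(\IC(\varphi,\tau'))$ to the class of $\ext(V/V^x)^*\otimes\tau'$ in the representation ring of $S_\varphi$, and it kills the other constituents. Multiplication by $\ext(V/V^x)^*$ is injective on this ring, since that class is $1$ plus terms of negative height. This gives the multiplicities.
\end{proof}

This completes the proof of Theorem \ref{thm:III}.

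\subsection{Some consequences}

\begin{remark}\label{rem:alg}
The map $K_0(\mc A(a))\to K$ is injective, and Theorem \ref{thm:char} gives the images of the simple objects. The image of an Eisenstein series is given by \eqref{eq:grEis}. So all multiplicities in Eisenstein series are determined by data attached to the nilpotent cones of $H$ and its Levi subgroups.

By the proof of Theorem \ref{thm:nonbasic}, the classes of the objects $\Eis_{P_b^\op}\mc F_\pi$ form a basis of $K_0(\mc C_\lambda)$ that is unitriangular with respect to the simple objects. We can therefore expand any Hecke translate in this basis. Under \eqref{eq:CLLC}, the coefficients are the multiplicities of irreducible representations in the Euler characteristics of its stalks, that is, in the alternating sum of the cohomology of local shtuka spaces.
\end{remark}

\begin{example}
Let $G=\mathrm{PGL}_2$, and let $\lambda$ be the parameter of the trivial representation. Then $H=\mathbb G_m$ acts on the line $V$ with weight $2$, so $\mc N=0$ and $Z=[-2,0]$. The simple objects are the line bundles $\mc O_V(k)\in\mc A(-k/2)$, and three of them are basic. The Steinberg and trivial representations give $\mc O_V$ and $\mc O_V(-2)[1]$, and $\mc O_V(-1)$ is the cuspidal vector bundle. The standard Hecke operator takes $\mc O_V(-1)$ to $\mc O_V\oplus\mc O_V(-2)$. This agrees with the compactly supported cohomology of the Drinfeld half-plane, in which the Steinberg and trivial representations occur in consecutive degrees.
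\end{example}

\begin{example}
Let $G=\mathrm{GL}_4$, and let $\lambda$ be unramified with $\lambda(\frob)=\operatorname{diag}(1,1,q,q)$. Then $H=\mathrm{GL}_2\times\mathrm{GL}_2$, and $V$ is the space of $2\times2$ matrices. For a Borel subgroup whose Lie algebra contains $V$, the principal series is $\varpi^*\mc O_{\mc N}$, with Clifford module $\Delta(\mc O_{\mc N})$.

For $\mathrm{GL}_2$, the tensor product of $\mc O_{\mc N}$ with the standard representation is a self-extension of a simple object. So here $[V^*]_v[\mc O_{\mc N}]=(v+v^{-1})^2[E_1]$ for a simple object $E_1$. The recursion \eqref{eq:rec} gives $c_1=(v+v^{-1})[E_1]$, and
\[
v[V^*]_v[\mc O_{\mc N}]-c_1=(v+v^3)[E_1].
\]
Thus $L(E_1)$ occurs twice in the principal series. The polynomial $v(1+v^2)$ recovers the intersection cohomology of the cone of singular $2\times2$ matrices, which gives this multiplicity in the classical theory.
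\end{example}

\end{document}
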